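\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{egs}[thm]{Examples}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\DB}{\underline{\Omega}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\rk}{rk}

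\begin{document}

\title{Kodaira vanishing for singular varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all reductions of a projective Cohen--Macaulay Du Bois variety satisfy Kodaira vanishing for every ample line bundle, whether or not it lifts. The same uniformity holds for the vanishing theorems of Saito, Koll\'ar, and Ambro--Fujino. As a consequence, Kodaira vanishing holds for Cohen--Macaulay log canonical or $F$-injective varieties of bounded degree in large characteristic. No ordinarity hypothesis is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kodaira vanishing says that $H^i(X,L^{-1})=0$ for $i<\dim X$ when $L$ is an ample line bundle on a smooth complex projective variety $X$. It remains true when $X$ is Cohen--Macaulay and Du Bois (see \cite{KSS10}), and this is the generality needed for log canonical varieties and for moduli theory. In positive characteristic it fails even for smooth surfaces \cite{Ray78}.

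For a fixed smooth variety, such failures occur only at small primes. By the theorem of Deligne, Illusie, and Raynaud \cite{DI87}, the reduction of $X$ modulo $p\gg 0$ satisfies Kodaira vanishing for \emph{every} ample line bundle on it. Semicontinuity does not give this. It treats one line bundle at a time, and it says nothing about the new line bundles that appear when the Picard number jumps. The purpose of this article is to obtain the same uniformity for singular varieties.

\begin{defi}\label{defi:uniform}
Let $X$ be a complex projective variety. An object $K\in D^b_{\rm coh}(X)$ \emph{satisfies uniform vanishing} if, for almost all reductions $(X_s,K_s)$ to positive characteristic (see Subsection \ref{ss:notation}), we have
\[
H^i(X_s,K_s\otimes L)=0 \quad\text{for all $i>0$ and all ample line bundles $L$ on $X_s$.}
\]
\end{defi}

\begin{ques}\label{ques:main}
Let $X$ be a complex projective variety which is Cohen--Macaulay and Du Bois. Do almost all reductions of $X$ satisfy Kodaira vanishing for all ample line bundles? Equivalently, does $\omega_X$ satisfy uniform vanishing?
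\end{ques}

If $f\colon Y\to X$ is a resolution, then Hara's extension of Deligne--Illusie to $\Q$-divisors \cite[Corollary 3.8]{Har98} shows that $f_*\omega_Y$ satisfies uniform vanishing. This answers the question when $X$ has rational singularities away from finitely many points. To our knowledge the general case was open, already for log canonical $X$.

Two standard approaches are unavailable. Vanishing theorems on singular varieties in characteristic $p$ usually rest on a global Frobenius splitting (see \cite{Kaw26} for recent results), whereas the reductions of a Du Bois variety can fail to be $F$-injective for infinitely many primes. In characteristic zero one argues through injectivity theorems, and these can fail modulo every prime (Examples \ref{egs}).

Our main theorem answers Question \ref{ques:main}. It also shows that, for arbitrary singularities, a single Frobenius pullback removes the failure of Kodaira vanishing.

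\begin{thm}\label{thm:main}
Let $X$ be a complex projective variety and set $r:=\depth\DB^0_X$, so that $r\geq\depth\cO_X$. For almost all reductions $X_s$, of characteristic $p$, for every ample line bundle $L$ on $X_s$, and for every $i<r$:
\begin{enumerate}
\item if $X$ is Du Bois, then $H^i(X_s,L^{-1})=0$,
\item in general, the Frobenius map $H^i(X_s,L^{-1})\to H^i(X_s,L^{-p})$ is zero.
\end{enumerate}
\end{thm}

Dirks and Witaszek \cite{DW26} showed that if $\DB^0_X$ is Cohen--Macaulay, then Frobenius is nilpotent on the lower local cohomology of almost all reductions. Statement (2) is a global counterpart of that result, with an exponent independent of $L$ and $p$.

We deduce Theorem \ref{thm:main} from a uniform version of Saito's vanishing theorem \cite[Proposition 2.33]{Sai90}.

\begin{thm}\label{thm:saito}
Let $M$ be a mixed Hodge module on a complex projective variety $X$. Then $\Gr^F_k\DR(M)$ satisfies uniform vanishing for every $k\in\Z$.
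\end{thm}

This gives uniform versions of the vanishing theorems of Guill\'en--Navarro Aznar--Pascual Gainza--Puerta \cite{GNPP88}, Koll\'ar \cite{Kol86}, and Ambro--Fujino \cite{Amb03,Fuj11}.

\begin{cor}\label{cor:package}
Let $X$ be a complex projective variety. Each of the following holds for almost all $s$.
\begin{enumerate}
\item $H^j(X_s,(\DB^i_X)_s\otimes L)=0$ for all $i+j>\dim X$ and all ample $L$ on $X_s$.
\item Fix a morphism $g\colon V\to X$ from a smooth projective variety and a reduced simple normal crossing divisor $B$ on $V$. Then
\[
H^i(X_s,R^j(g_s)_*\omega_{V_s}(B_s)\otimes L)=0
\]
for all $i>0$, all $j$, and all ample $L$ on $X_s$.
\item Fix a $\Q$-divisor $\Delta\geq0$ such that $(X,\Delta)$ is log canonical. Then $H^i(X_s,L)=0$ for all $i>0$ and all line bundles $L$ on $X_s$ such that $L-(K_{X_s}+\Delta_s)$ is ample.
\end{enumerate}
\end{cor}

We also obtain a statement purely in positive characteristic. No bound is imposed on $L$ or on $\Delta$.

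\begin{cor}\label{cor:bounded}
For all positive integers $N$ and $d$ there is an integer $p_0$ with the following property. Let $k$ be an algebraically closed field of characteristic $p>p_0$, let $X\subseteq\PP^N_k$ be a reduced subscheme cut out scheme-theoretically by forms of degree $d$, and let $L$ be any ample line bundle on $X$. Then:
\begin{enumerate}
\item the Frobenius map $H^i(X,L^{-1})\to H^i(X,L^{-p})$ is zero for $i<\depth\cO_X$,
\item if $X$ is $F$-injective, then $H^i(X,L^{-1})=0$ for $i<\depth\cO_X$,
\item if $X$ is normal and irreducible, and $(X,\Delta)$ is log canonical for some $\Delta\geq0$, then $H^i(X,\omega_X\otimes L)=0$ for $i>0$.
\end{enumerate}
\end{cor}

\begin{rmk}
The main input from positive characteristic is Arapura's vanishing theorem for logarithmic Higgs bundles on smooth liftable varieties \cite{Ara19}. He used it to reprove a special case of Saito's theorem over $\C$. Fractional twists over $\C$ were treated in \cite{AHL19}, and reduction modulo $p$ was applied to vanishing theorems on singular complex varieties in \cite{Ara11}. What we add is a reduction of the singular case to finitely many Higgs bundles, chosen before $p$ and $L$, together with auxiliary covers which depend on $L$ but cost no further primes. We reduce $\DB^0_X$ modulo $p$ through a simple normal crossing divisor, as is done in \cite{Sch09,BST17,DW26}.
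\end{rmk}

Two limitations should be noted. Our argument gives no explicit value of $p_0$. It also does not treat arbitrary nef and big line bundles on the reductions, and we do not know whether they satisfy the analogous statement, even for smooth $X$ (cf.\ \cite[\S11]{EV92}).

\section{Preliminaries}

\subsection{Notation and terminology}\label{ss:notation}
\begin{itemize}
\item Varieties are reduced, separated, and of finite type over a field. They may be reducible. We abbreviate simple normal crossing to \emph{snc}.
\item For $K\in D^b_{\rm coh}(X)$, we write $\depth K$ for the least $i$ such that $H^i_x(K)\neq0$ at some closed point $x$. We set $\mathbb{D}(K):=R\cH om(K,\omega^\bullet_X)$. By local duality, $\depth K\geq r$ if and only if $\mathbb{D}(K)$ lies in degrees $\leq -r$.
\item A variety in characteristic $p>0$ is \emph{$F$-injective} if Frobenius acts injectively on $H^i_x(\cO_X)$ for all $i$ and all closed points $x$.
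\item Finitely many complex varieties, coherent complexes, and morphisms between them have a model over a finitely generated subring $A\subseteq\C$. We always take $A$ smooth over $\Z$, and the varieties and cohomology sheaves flat over $A$.
\item A \emph{reduction} is the fiber over a morphism $s\colon\Spec k\to\Spec A$, with $k$ algebraically closed of positive characteristic. Complexes are restricted in the derived sense. A statement holds for \emph{almost all} $s$ if it holds for every $s$ after $A$ is enlarged, for instance localized.
\end{itemize}
We use the usual consequences of generic flatness freely. For a fixed complex $K$ and a fixed proper morphism $g$, we have $\cH^j(K_s)=\cH^j(K)_s$ and $(Rg_*K)_s=R(g_s)_*K_s$ for almost all $s$. Likewise, a given exact triangle, direct sum decomposition, or injection of sheaves persists for almost all $s$, and so does relative ampleness.

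\begin{lem}\label{lem:formal}
Uniform vanishing passes to direct summands, and from $K$ to $K[1]$. Suppose that $K'\to K\to K''\xrightarrow{+1}$ is an exact triangle and that $K'$ satisfies uniform vanishing. Then $K$ satisfies it if and only if $K''$ does.

In particular, a complex in degrees $\leq0$ satisfies uniform vanishing if all of its cohomology sheaves do.
\end{lem}
\begin{proof}
Spread out the decomposition or the triangle, and use the long exact sequence of cohomology. The last assertion follows from the truncation triangles.
\end{proof}

\subsection{Du Bois complexes}
We denote the Du Bois complexes of a complex variety $X$ by $\DB^i_X$. The variety is \emph{Du Bois} if $\cO_X\to\DB^0_X$ is an isomorphism. We need two facts about this map.

\begin{thm}[{\cite[Theorem 3.3]{KS16}}]\label{thm:KS}
The maps $\cH^j(\mathbb{D}(\DB^0_X))\to\cH^j(\omega_X^\bullet)$ are injective for all $j$. In particular, $\depth\DB^0_X\geq\depth\cO_X$.
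\end{thm}

\begin{setting}\label{setting:embedded}
Let $X$ be a complex projective variety, embedded with codimension at least two in a projective space $W$. Let $\pi\colon T\to W$ be a log resolution of the ideal of $X$, obtained by blowing up centers lying over $X$. Set $G:=\pi^{-1}(X)^{\rm red}$, which is an snc divisor, and let $\rho\colon G\to X$ be the induced morphism.
\end{setting}

\begin{thm}[\cite{Sch07}]\label{thm:schwede}
In Setting \ref{setting:embedded}, the natural map $\DB^0_X\to R\rho_*\cO_G$ is an isomorphism.
\end{thm}

\subsection{Logarithmic Higgs bundles}
Let $Y$ be a smooth projective variety of dimension $n$, with an snc divisor $D$ and a polarization. A \emph{Higgs bundle} on $(Y,D)$ is a vector bundle $E$ with an $\cO_Y$-linear map $\theta\colon E\to E\otimes\Omega^1_Y(\log D)$ such that $\theta\wedge\theta=0$. It is \emph{semistable} if no nonzero $\theta$-invariant subsheaf has larger slope than $E$. We write
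\[
\DR(E,\theta):=\big[E\to E\otimes\Omega^1_Y(\log D)\to\cdots\to E\otimes\Omega^n_Y(\log D)\big],
\]
placed in degrees $0,\dots,n$. Its differentials are $\cO_Y$-linear.

\begin{thm}[{\cite[Theorem 1]{Ara19}, see also \cite{Lan22}}]\label{thm:arapura}
Let $(Y,D)$ be as above over an algebraically closed field $k$ of characteristic $p$, and assume that it lifts to $W_2(k)$. Let $(E,\theta)$ be a nilpotent semistable Higgs bundle on $(Y,D)$ whose Chern classes vanish in $\Q_\ell$-cohomology, with $n+\rk E<p$. Then
\[
H^i(Y,\DR(E,\theta)\otimes L)=0
\]
for all $i>n$ and all ample line bundles $L$ on $Y$.
\end{thm}

The theorem is proved by iterating the Ogus--Vologodsky correspondence \cite{OV07} along a Higgs--de Rham flow \cite{LSZ19}. Each step replaces $L$ by $L^p$, and no lift of $L$ is required.

\begin{setting}\label{setting:VHS}
Let $(Y,D)$ be a polarized projective snc pair over $\C$ of dimension $n\geq 1$. Let $\mathbb V$ be a polarizable variation of $\Q$-Hodge structure on $Y\setminus D$ with unipotent local monodromy along $D$. Let $(E,\theta)$ be the associated graded of Deligne's canonical extension of $\mathbb V$ with respect to the Hodge filtration.
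\end{setting}

\begin{lem}\label{lem:higgsmodp}
In Setting \ref{setting:VHS}, the pair $(Y_s,D_s)$ and the Higgs bundle $(E_s,\theta_s)$ satisfy the hypotheses of Theorem \ref{thm:arapura} for almost all $s$.
\end{lem}
\begin{proof}
This is the standard reduction step from \cite{Ara19}. The field $\theta$ is nilpotent because it shifts the grading. The canonical extension has nilpotent residues, so its rational Chern classes vanish \cite[Appendix B]{EV86}, and they agree with those of $E$. By \cite{Sim90}, the restriction of $(E,\theta)$ to a general complete intersection curve is polystable of degree zero. Hence $(E,\theta)$ is semistable.

Nilpotence passes to reductions. So does the vanishing of Chern classes, by smooth proper base change, once $\ell$ is inverted in $A$. Semistability is an open condition on the base: the proof of \cite[Proposition 2.3.1]{HL10} applies, since $\theta$-invariance is a closed condition on the relative Quot scheme. Finally, $s$ lifts to $W_2(k)$ because $A$ is smooth over $\Z$, and we may invert all primes up to $n+\rk E$.
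\end{proof}

\subsection{Mixed Hodge modules}
We use Saito's algebraic mixed Hodge modules \cite{Sai90}, with underlying right $\mathcal D$-modules. For a complex projective variety $X$ there are triangulated functors
\[
\Gr^F_k\DR\colon D^b\MHM(X)\to D^b_{\rm coh}(X).
\]
We refer to \cite{Sai90,Sai00,Sch16,Par23} for their construction on singular varieties and for the following properties.
\begin{enumerate}
\item[(H1)] They commute with proper pushforward, and $\mathbb{D}(\Gr^F_k\DR(M))\cong\Gr^F_{-k}\DR(\mathbf DM)$, where $\mathbf D$ is the duality of mixed Hodge modules.
\item[(H2)] If $M\in\MHM(X)$ and $F_{k-1}M=0$, then $\Gr^F_k\DR(M)$ is the sheaf $F_kM$ in degree zero.
\item[(H3)] We have $\Gr^F_{-i}\DR(\Q^H_X)\cong\DB^i_X[-i]$, which is zero for $i<0$. The complex $\Q^H_X[\dim X]$ lies in degrees $\leq0$.
\item[(H4)] In Setting \ref{setting:VHS}, let $j\colon Y\setminus D\to Y$ be the inclusion and let $\mathbb V^H$ be the Hodge module given by $\mathbb V$. Then, by \cite[\S3.11]{Sai90},
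\[
\bigoplus_k\Gr^F_k\DR(j_!\mathbb V^H)\cong\DR(E,\theta)\otimes\cO_Y(-D)[n].
\]
Moreover, $\Gr^F_{-i}\DR(j_*\Q^H_{Y\setminus D}[n])\cong\Omega^i_Y(\log D)[n-i]$.
\end{enumerate}

\begin{lem}\label{lem:lowest}
Let $M\in D^b\MHM(X)$ satisfy $\Gr^F_k\DR(M)=0$ for all $k<k_0$. Then, for every $j$,
\[
\cH^j\big(\Gr^F_{k_0}\DR(M)\big)\cong\Gr^F_{k_0}\DR(H^jM).
\]
\end{lem}
\begin{proof}
We may assume that $M\neq0$. Let $k_1$ be the least integer such that $F_{k_1}H^jM\neq0$ for some $j$. For $k\leq k_1$, property (H2) and the truncation triangles give
\[
\cH^j\big(\Gr^F_k\DR(M)\big)\cong\Gr^F_k\DR(H^jM)=F_kH^jM.
\]
In particular $\Gr^F_{k_1}\DR(M)\neq0$. Thus $k_0\leq k_1$, and we may take $k=k_0$.
\end{proof}

\section{Proof of the main theorem}

We begin with the key lemma, which allows a fractional perturbation of the line bundle in Theorem \ref{thm:arapura}. It uses the covering construction of Bloch--Gieseker and Kawamata (see \cite[\S3]{EV92}). The degree of the cover may be much larger than $p$. This is harmless, because the cover changes neither the dimension nor the rank.

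\begin{lem}\label{lem:key}
Let $(Y,D)$ and $(E,\theta)$ satisfy the hypotheses of Theorem \ref{thm:arapura}, with $n\geq1$. Let $N$ be a line bundle on $Y$ such that $N-\Delta$ is ample for some $\Q$-divisor $\Delta$ supported on $D$ with coefficients in $[0,1)$. Then
\[
H^i(Y,\DR(E,\theta)\otimes N(-D))=0\quad\text{for all } i>n.
\]
\end{lem}
\begin{proof}
Write $D=D_1+\dots+D_c$ with each $D_a$ smooth. Since ampleness is open, we may perturb $\Delta$ and assume that
\[
\Delta=\sum_a\frac{b_a}{m}D_a,\qquad 0<b_a<m,\qquad p\nmid m.
\]
Fix a lift $(\widetilde Y,\sum\widetilde D_a)$ over $W_2(k)$. It is projective, since a $p$-th power of any line bundle on $Y$ lifts.

We first extract $m$-th roots of the line bundles $\cO_Y(D_a)$. Choose a line bundle $\widetilde A_0$ on $\widetilde Y$ so ample that $\widetilde A_0$ and all $\widetilde A_a:=\widetilde A_0(\widetilde D_a)$ restrict to very ample line bundles on $Y$ with vanishing $H^1$. For each $0\leq a\leq c$, choose $n+1$ general sections of $\widetilde A_a|_Y$. By Bertini's theorem, their divisors together with $D$ form an snc divisor. In particular, no such collection of $n+1$ sections has a common zero. Lift the sections to $\widetilde Y$ and form the cartesian square
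\[
\begin{tikzcd}
\widetilde Y' \ar[r]\ar[d] & (\PP^n_{W_2(k)})^{c+1}\ar[d,"{[m]}"]\\
\widetilde Y\ar[r] & (\PP^n_{W_2(k)})^{c+1},
\end{tikzcd}
\]
where $[m]$ raises all homogeneous coordinates to the $m$-th power. Let $\sigma\colon Y'\to Y$ be the special fiber of the left arrow. It is the quotient by a finite group $\Gamma'$ of order prime to $p$.

\'Etale locally, $\sigma$ extracts $m$-th roots of some coordinates, different from those defining $D$. Hence $Y'$ is smooth, and $D':=\sigma^*D$ is a reduced snc divisor. If $x=t^m$, then the regular invariant multiples of $dt$ are generated by $t^{m-1}dt=dx/m$. Therefore
\begin{equation}\label{eq:inv1}
\big(\sigma_*\Omega^q_{Y'}(\log D')\big)^{\Gamma'}=\Omega^q_Y(\log D).
\end{equation}

By construction, the pullback of $\cO(\widetilde D_a)=\widetilde A_a\otimes\widetilde A_0^{-1}$ to $\widetilde Y'$ is an $m$-th power. Let $\widetilde Y''\to\widetilde Y'$ be the fiber product of the resulting $m$-fold cyclic covers, branched along the pullbacks of the $\widetilde D_a$. Let $\tau\colon Y''\to Y'$ be its special fiber, with group $\Gamma''=\mu_m^c$. Then $Y''$ is smooth, $\tau^*\sigma^*D_a=mD''_a$, and $D'':=\sum D''_a$ is snc. The pair $(Y'',D'')$ lifts to $W_2(k)$ by construction. We have $\Omega^q_{Y''}(\log D'')=\tau^*\Omega^q_{Y'}(\log D')$. Since $0<b_a<m$, it follows that
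\begin{equation}\label{eq:inv2}
\Big(\tau_*\Omega^q_{Y''}(\log D'')\big(-\textstyle\sum b_aD''_a\big)\Big)^{\Gamma''}=\Omega^q_{Y'}(\log D')(-D').
\end{equation}

Let $(E'',\theta'')$ be the pullback of $(E,\theta)$ to $(Y'',D'')$. It is nilpotent, has vanishing Chern classes, and has the same rank as $E$. It is also semistable for the pulled back polarization on each connected component. Indeed, for each of the two Galois covers, a maximal destabilizing Higgs subsheaf would be Galois invariant. It would then descend at the generic point, and the saturation of the descended subsheaf would destabilize the Higgs bundle downstairs.

The line bundle $L'':=\tau^*\sigma^*N(-\sum b_aD''_a)$ is ample, because it represents the pullback of $N-\Delta$. Theorem \ref{thm:arapura}, applied to each component of $Y''$, gives
\[
H^i(Y'',\DR(E'',\theta'')\otimes L'')=0\quad\text{for } i>n.
\]
The differentials of this complex are linear and equivariant, and the orders of $\Gamma'$ and $\Gamma''$ are prime to $p$. By \eqref{eq:inv2}, \eqref{eq:inv1}, and the projection formula, taking invariants twice exhibits $\DR(E,\theta)\otimes N(-D)$ as a direct summand of its pushforward to $Y$. The lemma follows.
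\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:saito}]
We argue by induction on $n:=\dim\Supp M$. If $n=0$, then $\Gr^F_k\DR(M)$ is a sheaf with finite support and there is nothing to prove. Assume that $n\geq1$. Mixed Hodge modules have finite length, so by Lemma \ref{lem:formal} we may assume that $M$ is simple. Then $Z:=\Supp M$ is irreducible, and $M$ is the intermediate extension of a polarizable variation $\mathbb V$ on a smooth affine dense open subset $U\subseteq Z$.

\medskip
\noindent\textbf{Part 1.} \emph{Reduction to an snc pair.}

The immersion $j\colon U\to X$ is affine, so $j_!\mathbb V^H$ is a mixed Hodge module. There is an exact sequence
\[
0\to M'\to j_!\mathbb V^H\to M\to0
\]
with $M'$ supported on $Z\setminus U$. By induction and Lemma \ref{lem:formal}, it is enough to treat $j_!\mathbb V^H$.

The monodromy group of $\mathbb V$ is finitely generated, so it lies in ${\rm GL}_e(\Z[1/b])$ for some $e$ and $b$. Fix an odd prime $\ell\nmid b$, and let $u\colon U'\to U$ be the finite \'etale cover given by the kernel of reduction modulo $\ell$. The local monodromies of a Hodge module are quasi-unipotent, and a quasi-unipotent matrix congruent to the identity modulo $\ell$ is unipotent. Hence $u^*\mathbb V$ has unipotent local monodromy on every snc compactification of $U'$.

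Let $Z'$ be the normalization of $Z$ in $U'$. Blowing up centers outside $U'$, we obtain a log resolution $Y\to Z'$ such that $D:=Y\setminus U'$ is an snc divisor. We get a commutative diagram
\[
\begin{tikzcd}
U'\ar[r,hook,"j'"]\ar[d,swap,"u"] & Y\ar[d,"g"]\\
U\ar[r,hook,"j"] & X.
\end{tikzcd}
\]
Since $Z'\to X$ is finite, there is an effective divisor $P$ supported on $D$ such that $-P$ is $g$-ample. The pair $(Y,D)$ and the variation $u^*\mathbb V$ are as in Setting \ref{setting:VHS}. Let $(E,\theta)$ be the corresponding Higgs bundle.

The module $j_!\mathbb V^H$ is a direct summand of $j_!u_*(u^*\mathbb V)^H=g_*j'_!(u^*\mathbb V)^H$. By (H1) and (H4), $\Gr^F_k\DR(j_!\mathbb V^H)$ is therefore a direct summand of
\[
K:=Rg_*\big(\DR(E,\theta)\otimes\cO_Y(-D)\big)[n].
\]

\medskip
\noindent\textbf{Part 2.} \emph{The complex $K$ satisfies uniform vanishing.}

Spread out $g$, $D$, $P$, and $(E,\theta)$. Enlarge $A$ so that, for every $s$, the conclusion of Lemma \ref{lem:higgsmodp} holds and $-P_s$ is $g_s$-ample. No line bundle has been chosen so far, and $A$ will not be changed again.

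Fix $s$ and an ample line bundle $L$ on $X_s$. For a small rational $\epsilon>0$, depending on $L$, the class $g_s^*L-\epsilon P_s$ is ample and $\epsilon P_s$ has coefficients less than one. Apply Lemma \ref{lem:key} with $N=g_s^*L$ and $\Delta=\epsilon P_s$. By the projection formula,
\[
H^i(X_s,K_s\otimes L)=H^{n+i}\big(Y_s,\DR(E_s,\theta_s)\otimes g_s^*L(-D_s)\big)=0
\]
for all $i>0$, as required.
\end{proof}

To pass from the Du Bois complex to the structure sheaf, we compare both with Frobenius. The map $\cO_{X_s}\to R(\rho_s)_*\cO_{G_s}$ becomes an isomorphism after perfection (see \cite{BST17,DW26}). We need the following quantitative form of this fact, whose proof follows the argument of \cite{Sch09}.

\begin{lem}\label{lem:frobenius}
In Setting \ref{setting:embedded}, for almost all $s$, the Frobenius map of $X_s$ factors in $D(X_s)$ as
\[
\cO_{X_s}\xrightarrow{\rho_s^*}R(\rho_s)_*\cO_{G_s}\to F_*\cO_{X_s}.
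\]
\end{lem}
\begin{proof}
Choose an effective divisor $G'$ with support $G$ such that $-G'$ is $\pi$-ample. After replacing $G'$ by a multiple, we have $R^{>0}\pi_*\cO_T(-G')=0$. Let $X'\subseteq W$ be the thickening of $X$ defined by the ideal $\pi_*\cO_T(-G')$. View $G'$ as a subscheme of $T$, and let $\rho'\colon G'\to X'$ be the induced morphism. Since $R\pi_*\cO_T=\cO_W$, we have
\begin{equation}\label{eq:thick}
R\rho'_*\cO_{G'}=\cO_{X'}.
\end{equation}

Spread out these data. For almost all $s$, the equality \eqref{eq:thick} persists, and the ideals of $G_s$ in $G'_s$ and of $X_s$ in $X'_s$ have vanishing $p$-th powers. The absolute Frobenius morphisms of $G'_s$ and $X'_s$ then factor through $G_s$ and $X_s$, and we obtain a commutative square
\[
\begin{tikzcd}
G'_s\ar[r]\ar[d,swap,"\rho'_s"] & G_s\ar[d,"\rho_s"]\\
X'_s\ar[r,"\phi"] & X_s.
\end{tikzcd}
\]
The restriction of $\phi$ to $X_s$ is the Frobenius of $X_s$. Thus the composition
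\[
\cO_{X_s}\to R(\rho_s)_*\cO_{G_s}\to\phi_*R(\rho'_s)_*\cO_{G'_s}=\phi_*\cO_{X'_s}\to F_*\cO_{X_s}
\]
is the Frobenius map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in Setting \ref{setting:embedded} and put $m:=\dim G$. By (H1) and (H3), we have $\Gr^F_k\DR(\mathbf D\Q^H_X)=0$ for $k<0$. Together with Theorem \ref{thm:schwede} and Grothendieck duality, they also give
\[
\Gr^F_0\DR(\mathbf D\Q^H_X)\cong\mathbb{D}(\DB^0_X)\cong R\rho_*\omega_G[m].
\]
By Lemma \ref{lem:lowest} and Theorem \ref{thm:saito}, every cohomology sheaf of this complex satisfies uniform vanishing. The complex lies in degrees $\leq -r$, because $r=\depth\DB^0_X$. By Lemma \ref{lem:formal}, $R\rho_*\omega_G[m-r]$ satisfies uniform vanishing.

Hence, for almost all $s$ and every ample $L$ on $X_s$, we have $H^j(G_s,\omega_{G_s}\otimes\rho_s^*L)=0$ for $j>m-r$. Serre duality on the snc divisor $G_s$ turns this into
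\begin{equation}\label{eq:DBvanishing}
H^i\big(X_s,R(\rho_s)_*\cO_{G_s}\otimes L^{-1}\big)=H^i(G_s,\rho_s^*L^{-1})=0\quad\text{for } i<r.
\end{equation}

If $X$ is Du Bois, then $R(\rho_s)_*\cO_{G_s}=\cO_{X_s}$ for almost all $s$, which proves (1). In general, tensor the factorization of Lemma \ref{lem:frobenius} with $L^{-1}$. The Frobenius map $H^i(X_s,L^{-1})\to H^i(X_s,L^{-p})$ then factors through the group in \eqref{eq:DBvanishing}, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:package}]
(1) The complex $\Q^H_X[\dim X]$ lies in degrees $\leq0$. Apply Theorem \ref{thm:saito} to its cohomology modules. By Lemma \ref{lem:formal} and (H3), $\DB^i_X[\dim X-i]$ satisfies uniform vanishing.

(2) We may assume that $V$ is connected, of dimension $v$. Let $\iota\colon V\setminus B\to V$ be the inclusion and set $M:=g_*\iota_*\Q^H_{V\setminus B}[v]$. By (H1) and (H4), $\Gr^F_k\DR(M)$ vanishes for $k<-v$ and equals $Rg_*\omega_V(B)$ for $k=-v$. Now apply Lemma \ref{lem:lowest} and Theorem \ref{thm:saito}.

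(3) We reduce to (2) by the usual covering arguments, all carried out over $\C$. Let $f\colon Y\to X$ be a log resolution and write
\[
f^*(K_X+\Delta)=K_Y+B+\Theta-P.
\]
Here $B$ is the reduced part of coefficient one, $\Theta$ has coefficients in $[0,1)$, and $P$ is integral, effective, and exceptional. The divisor $B+\Theta$ has snc support, and $B$ and $\Theta$ have no common component. Choose $m\geq2$ such that $m(K_X+\Delta)$ is Cartier.

Write $m(K_X+\Delta)$ as a difference of very ample divisors, and apply the first construction in the proof of Lemma \ref{lem:key} to general sections of these. We obtain a finite flat cover $\nu\colon X'\to X$ and a line bundle $N$ on $X'$ with $N^m\cong\nu^*\cO_X(m(K_X+\Delta))$. By Bertini's theorem, $Y':=Y\times_XX'$ is smooth and the pullback of $\Supp(B+\Theta)$ is reduced and snc. Let $f'\colon Y'\to X'$ and $\nu'\colon Y'\to Y$ be the projections, and set
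\[
B':=\nu'^*B,\qquad Q:=\nu'^*\cO_Y(P-K_Y-B)\otimes f'^*N,\qquad \mathcal G:=f'_*\big(\omega_{Y'}(B')\otimes Q\big).
\]

We have $Q^m\cong\cO_{Y'}(m\nu'^*\Theta)$. Let $\tau\colon Y''\to Y'$ be the corresponding normalized cyclic cover, so that $\omega_{Y'}\otimes Q$ is a direct summand of $\tau_*\omega_{Y''}$. The divisor $B'':=\tau^*B'$ is reduced, and $(Y'',B'')$ is log canonical, and klt away from $B''$. Hence $\mu_*\omega_V(B_V)=\omega_{Y''}(B'')$ for a log resolution $\mu\colon V\to Y''$ with $B_V:=(\mu^*B'')^{\rm red}$. Thus $\mathcal G$ is a direct summand of the pushforward of $\omega_V(B_V)$ to $X'$, and it satisfies uniform vanishing by (2).

Finally, $\omega_Y$ is a direct summand of $\nu'_*\omega_{Y'}$, so $\cO_X=f_*\cO_Y(P)$ is a direct summand of $\nu_*(\mathcal G\otimes N^{-1})$. If $L-(K_{X_s}+\Delta_s)$ is ample, then so is $\nu_s^*L\otimes N_s^{-1}$. Therefore $H^i(X_s,L)$ is a direct summand of
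\[
H^i(X'_s,\mathcal G_s\otimes\nu_s^*L\otimes N_s^{-1}),
\]
which vanishes for $i>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounded}]
All the schemes in question are geometric fibers of one projective family over an affine space $S$ over $\Z$, which parametrizes $\binom{N+d}{d}$-tuples of forms of degree $d$. An integral closed subscheme of $S$ that does not dominate $\Spec\Z$ involves only one prime. By Noetherian induction, it is therefore enough to fix an integral closed subscheme $S'\subseteq S$ dominating $\Spec\Z$, and to prove the assertions for the fibers of positive characteristic over a dense open subset of $S'$.

Embed the function field of $S'$ in $\C$, and let $X$ now denote the corresponding complex fiber. We take models over rings $A$ containing $\cO(S')$. By Chevalley's theorem, every geometric point of some dense open subset of $S'$ lifts to $\Spec A$. So it suffices to treat almost all reductions of $X$.

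Geometric reducedness, normality, and irreducibility of fibers are constructible conditions, and depth is generically constant. Thus we may assume that $X$ is reduced, and for (3) that it is normal and irreducible. We may also assume that $\depth\cO_{X_s}=\depth\cO_X$. Assertion (1) is then Theorem \ref{thm:main}(2).

For (2), spread out the injections of Theorem \ref{thm:KS}. By local duality, for almost all $s$ the maps
\[
H^i_x(\cO_{X_s})\to H^i_x(R(\rho_s)_*\cO_{G_s})
\]
are surjective for all $i$ and all closed points $x$. If $X_s$ is $F$-injective, they are also injective, by Lemma \ref{lem:frobenius}. In that case $\cO_{X_s}\cong R(\rho_s)_*\cO_{G_s}$, and \eqref{eq:DBvanishing} gives the claim.

For (3), let $f\colon Y\to X$ be a log resolution with reduced exceptional divisor $B$. For almost all $s$, the morphism $f_s$ is a resolution with reduced exceptional divisor $B_s$. Suppose that $(X_s,\Delta)$ is log canonical, and write $K_{Y_s}+\Delta_Y=f_s^*(K_{X_s}+\Delta)$. A nonzero local section $\eta$ of $\omega_{X_s}$ satisfies
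\[
{\rm div}_{Y_s}(\eta)+\Delta_Y=f_s^*\big({\rm div}_{X_s}(\eta)+\Delta\big)\geq0.
\]
The coefficients of $\Delta_Y$ are at most one, so $\eta$ has at most simple poles along $B_s$. Hence $\omega_{X_s}=(f_s)_*\omega_{Y_s}(B_s)$, and Corollary \ref{cor:package}(2) applies.
\end{proof}

We end with three examples which delimit the results.

\begin{egs}\label{egs}
\leavevmode
\begin{enumerate}
\item \emph{Vanishing for all ample line bundles over $\C$ does not imply uniform vanishing.} Let $(X,H)$ be a principally polarized abelian surface, defined over a number field, with geometric endomorphism ring $\Z$. Set $\mathcal F:=[2]_*\cO_X(-H)$. The cohomology of $\mathcal F\otimes L$ is that of a line bundle of class $4L-H$. Over $\C$ this class is ample whenever $L$ is, because ${\rm NS}(X)=\Z H$. So $\mathcal F\otimes L$ has no higher cohomology.

By \cite{Cha97}, $X_s$ is simple for infinitely many primes. By Tate's theorem, its N\'eron--Severi group over $\overline{\mathbf F}_p$ has rank at least two. It contains no nonzero class of square zero, since $X_s$ contains no elliptic curve. Pell's equation then gives ample classes $L$ with $L^2=2$ and $L\cdot H$ arbitrarily large. For these, $(4L-H)^2=34-8L\cdot H<0$, and so $H^1(X_s,\mathcal F_s\otimes L)\neq0$ by Riemann--Roch.

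\item \emph{Koll\'ar's injectivity theorem is not uniform.} Let $X$ be Atiyah's ruled surface, attached to the non-split self-extension of the trivial bundle on an elliptic curve. Let $C$ be its section of square zero, so that $K_X\sim-2C$. Since $h^0(\cO_X(C))=1$ and $\cO_C(C)$ is trivial, the map $H^1(\cO_X)\to H^1(\cO_X(C))$ is zero. The same holds for almost all reductions.

In characteristic $p$, the extension splits after pullback by multiplication by $p$, so $C_s$ is semiample. Nevertheless, the natural map
\[
H^1(X_s,\omega_{X_s}(2C_s))\to H^1(X_s,\omega_{X_s}(4C_s))
\]
is zero, and its source is nonzero.

\item \emph{The Du Bois hypothesis is needed in Theorem \ref{thm:main}(1)} (cf.\ \cite{AJ89}). Let $h\colon X\to\PP^1$ be the Weierstrass family of cuspidal cubics $y^2z=x^3$ with $\omega_{X/\PP^1}=h^*\cO(-1)$, and let $\Sigma$ be its section at infinity. The surface $X$ is Gorenstein. Its normalization is the Hirzebruch surface $\mathbf F_1$, on which $\Sigma^2=1$. Thus $L:=\cO_X(\Sigma)\otimes h^*\cO(1)$ is ample.

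We have $Rh_*(\omega_X\otimes L)=\omega_{\PP^1}$, so $H^1(X,L^{-1})\neq0$. The same computation applies to the reductions. By Theorem \ref{thm:main}(2), for large $p$ this class is killed by one Frobenius pullback.
\end{enumerate}
\end{egs}

\end{document}
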